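# Inverse Scattering Method with Radiation.

Claude

*Autonomous unpublished manuscript*

*Methodological part with examples: Distance between a solution of the Sine-Gordon Equation and its soliton part.*

## Abstract

For reflectionless data the Inverse Scattering Method gives a kink or an $N$-soliton exactly. We extend this result quantitatively to all solutions $u$ of the Sine-Gordon Equation with finite energy. Let $w$ be the $N$-soliton which shares $N$ eigenvalues and their norming data with $u$, and let $R$ be the difference of their energies. At every time the energy of $u-w$ lies between $R/(4N+2)$ and $(4N+2)R$. At every point $16\sin^2((u-w)/4)\le R$, whatever $N$ is. No smallness, weighted decay, or simplicity or separation of eigenvalues is assumed. Both orders in $N$ and the constant 16 are optimal. We also show that no energy bound independent of $N$ holds, even for the best fitting $N$-soliton at a single time.

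## Contents

1. Introduction.
2. Sine-Gordon Equation and its Finite Energy Solutions.
3. Comparison of Two Jost Matrices - Idea.
4. Linear Problem and Direct Method of Scattering.
5. Inverse Method for the Discrete Data.
6. Distance of a Solution from its Soliton Part.
7. Examples - Kinks, Breathers and the Size of the Constants.
8. Discussion.

# 1 Introduction.

The Sine-Gordon Equation has been solved by the Inverse Scattering Method since the 1970s [2], [3]. Hudák, Tóthová and Hudák [1] present the method and conclude that one imaginary eigenvalue and a vanishing reflection coefficient give the kink. They describe a general solution as a mixture of kinks, breathers and an oscillating field, but do not estimate that field.

Orbital stability of the kink was proved in [4], and by Bäcklund transformations in [5]. Muñoz and Palacios [6] proved it in the energy space for the breather, the two-kink and the kink-antikink. The wobbling kink under odd perturbations is treated in [7], where stability of the whole 3-soliton family is left open. These results concern small perturbations, and their constants are not explicit.

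Chen, Liu and Lu [8] obtained soliton resolution for generic data in weighted Sobolev spaces, and asymptotic stability of multisolitons in such spaces. For the kink see also [9], [10]. Weights are essential in these works.

The closest earlier result is due to Koch and Tataru [11], for the Nonlinear Schrödinger and modified Korteweg-de Vries Equations. They show that a small perturbation of an $N$-soliton stays close to one exact $N$-soliton, and that the energy not carried by solitons controls the distance. Multiple eigenvalues are allowed, but the constants depend on $N$ and on a compact set containing the eigenvalues. Multisolitons of the Korteweg-de Vries Equation are treated in [12].

Our aim is a global estimate with explicit constants. For a finite energy solution $u$ and its $N$-soliton part $w$ we prove, at all times,

$$K_N^{-1}\big(E(u)-E(w)\big)\le E(u-w)\le K_N\big(E(u)-E(w)\big),\qquad K_N=\big(\sqrt{N+1}+\sqrt N\big)^2, \tag{1}$$

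$$16\sin^2\frac{u-w}{4}\le E(u)-E(w). \tag{2}$$

Here $E$ is the energy and $K_N<4N+2$. The precise statements are VIII and IX, and their optimality is discussed in XII and XIII. The result of [1] is the case $N=1$, $E(u)=E(w)$. For $N=0$, (2) is the classical Bogomolny bound [16]. As far as we know, (1) and (2) are new for $N\ge1$.

Several tools are classical. Section 5 uses the dressing method [13], in a matrix form close to [14]. The expansions in II are the usual trace identities [3], and VII is an identity of Levinson type. Products of solutions for two different potentials go back to the Wronskian relations of [15].

# 2 Sine-Gordon Equation and its Finite Energy Solutions.

We use laboratory coordinates $(X,T)$ and light cone coordinates $x=(X+T)/2$, $t=(X-T)/2$. Then $u_x=u_X+u_T$, $u_t=u_X-u_T$, and the equation is

$$u_{TT}-u_{XX}+\sin u=0,\qquad\text{that is,}\qquad u_{xt}=\sin u. \tag{3}$$

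For real data $(u,u_T)$ at a fixed time put

$$E_\pm(u)=\int\Big(\tfrac12(u_X\pm u_T)^2+1-\cos u\Big)dX,\qquad E=\tfrac12(E_++E_-). \tag{4}$$

If $E(u)<\infty$, we normalize $u(-\infty)=0$, and then $u(+\infty)=2\pi\ell$ with an integer $\ell$. Data with the same $\ell$ differ by an element of $H^1\times L^2$, and we use this topology.

The Cauchy problem is globally well posed in this space, and $E_\pm$ are conserved (see for example [17]). Smoothness persists and the speed of propagation is 1. We call a solution *compact* if its data are smooth and equal $(0,0)$ for large negative $X$ and $(2\pi\ell,0)$ for large positive $X$. Such data are dense.

The symbol $E_\pm(u-w)$ means (4) evaluated on the difference of two solutions. It depends on $T$.

# 3 Comparison of Two Jost Matrices - Idea.

Let $Y$ and $B$ be the Jost matrices of $u$ and $w$. Since the discrete data agree, $F=YB^{-1}$ has no poles in the upper half-plane $\mathbb C_+$ of the spectral parameter. A contour integral then gives the $L^2$ norm of $F-I$ on the real axis exactly, in terms of $E_+(u)-E_+(w)$.

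We next construct a bounded function of $X$ whose derivative is the energy density of $u-w$, up to a constant factor and an error. The error is controlled by the total variation of the phase of the transmission coefficient of $w$. This variation is $2\pi N$, wherever the eigenvalues lie.

# 4 Linear Problem and Direct Method of Scattering.

Let $\sigma_j$ be the Pauli matrices and $S_u=\sigma_3\cos u+\sigma_1\sin u$. For matrices, $|\cdot|$ is the Hilbert-Schmidt norm and $^*$ is the adjoint. Equation (3) is the compatibility condition of

$$v_x=-\tfrac i2(\lambda\sigma_3+u_x\sigma_2)v,\qquad v_t=\tfrac{i}{2\lambda}S_u v. \tag{5}$$

This is the linear problem of [1] with $\lambda=2\zeta$. At fixed $T$ it gives $v_X=A_uv$, where

$$A_u=-\tfrac i4\big(\lambda\sigma_3+u_x\sigma_2-\lambda^{-1}S_u\big).$$

We put $k=(\lambda-1/\lambda)/4$ and $\theta=-\tfrac i2(\lambda x-t/\lambda)$.

**I.** *For finite energy data and $\lambda\in\mathbb C_+$ there is a unique matrix $Y=(\varphi,\psi)$ with*

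$$Y_X=A_uY+ikY\sigma_3,\qquad \varphi(-\infty)=e_1,\qquad \psi(+\infty)=e_2. \tag{6}$$

*It is holomorphic in $\lambda$ and depends smoothly on the data, locally uniformly in $(X,\lambda)$. Moreover $0<|\varphi|,|\psi|\le1$ and $Y(-\bar\lambda)=\overline{Y(\lambda)}$. The function $a=\det Y$ does not depend on $X$.*

Proof: The matrix $Q=A_u+ik\sigma_3$ has diagonal entries in $L^1$ and off-diagonal entries in $L^2$. Since $\operatorname{Im}k>0$, the equations

$$\varphi_1=1+\int_{-\infty}^X(Q\varphi)_1\,dX',\qquad \varphi_2=\int_{-\infty}^Xe^{2ik(X-X')}(Q\varphi)_2\,dX'$$

define a contraction in $L^\infty\times(L^2\cap L^\infty)$ on a half-line where these norms of $Q$ are small. This holds locally uniformly in $\lambda$ and in the data. We continue $\varphi$ by the differential equation.

The Wronskian of two solutions with the same limit is a multiple of $e^{2ikX}$ which is bounded at $-\infty$, so it vanishes. The Hermitian part of $A_u$ has norm at most $\operatorname{Im}k$, so $|\varphi|$ does not increase with $X$. The column $\psi$ is treated in the same way. The last claims follow from $A_u(-\bar\lambda)=\overline{A_u(\lambda)}$ and $\operatorname{tr}A_u=0$. ∎

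Put $G_u=\exp(-iu\sigma_2/2)$ and $\tilde u(X,T)=-u(X,-T)$. Then $G_u\sigma_3G_u^{-1}=S_u$ and $E_\pm(\tilde u)=E_\mp(u)$. Substitution in (6) shows that the Jost matrix of $\tilde u$ is

$$\tilde Y(X,-T,-1/\lambda)=G_u^{-1}\,Y(X,T,\lambda)\operatorname{diag}\big(1,(-1)^\ell\big). \tag{7}$$

**II.** *For a compact solution, $Y$ is continuous on $\overline{\mathbb C_+}$, and $|\varphi|=|\psi|=1$ for real $\lambda$. In $\overline{\mathbb C_+}$, uniformly in $X$,*

$$Y=I+\frac{Y_1}{\lambda}+O(\lambda^{-2})\quad(\lambda\to\infty),\qquad[\sigma_3,Y_1]=-u_x\sigma_2,\qquad\operatorname{tr}Y_1=-\tfrac i4E_+(u), \tag{8}$$

$$Y=G_u\operatorname{diag}\big(1,(-1)^\ell\big)+O(\lambda)\quad(\lambda\to0). \tag{9}$$

Proof: For real $\lambda$ the matrix $A_u$ is anti-Hermitian. Insert $\varphi_1=1+f_1/\lambda$ and $\varphi_2=g_1/\lambda+g_2/\lambda^2$ in (6). The terms of order $1$ and $\lambda^{-1}$ cancel if

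$$g_1=\tfrac i2u_x,\qquad f_1=-\tfrac i4\int_{-\infty}^X\big(\tfrac12u_x^2+1-\cos u\big)dX',\qquad \tfrac i2g_2=\partial_Xg_1-\tfrac14u_xf_1-\tfrac i4\sin u.$$

The remaining error is $O(\lambda^{-2})$ and has compact support in $X$. The flow does not increase norms, so $\varphi$ differs from this approximation by $O(\lambda^{-2})$. The same computation for $\psi$ gives $(Y_1)_{12}=\tfrac i2u_x$, and gives $(Y_1)_{22}$ as the complementary integral over $(X,\infty)$. This proves (8), and (9) follows from (7). ∎

We often use two consequences of Cauchy's theorem. If $f$ is holomorphic in $\mathbb C_+$, continuous on $\overline{\mathbb C_+}$ and equal to $f_1/\lambda+O(\lambda^{-2})$ at infinity, then

$$\text{p.v.}\!\int_{\mathbb R}f\,d\lambda=-i\pi f_1,\qquad|f(i\kappa)|^2\le\frac1{4\pi\kappa}\int_{\mathbb R}|f|^2d\lambda\quad(\kappa>0). \tag{10}$$

The zeros of $a$ in $\mathbb C_+$ are the *eigenvalues*. We always count them with multiplicity.

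**III.** *The eigenvalues are isolated and symmetric under $\lambda\mapsto-\bar\lambda$. The number of imaginary eigenvalues is finite and congruent to $\ell$ modulo 2.*

Proof: For compact data, $|a|\le1$ gives $|a-1|^2\le-2\operatorname{Re}(a-1)$. By (8), (10) and (7),

$$|a(i\kappa)-1|^2\le\frac{E_+}{8\kappa},\qquad|(-1)^\ell a(i\kappa)-1|^2\le\frac{\kappa E_-}{8}.$$

By I these bounds extend to all data. So the real function $a(i\kappa)$ tends to $(-1)^\ell$ as $\kappa\to0$ and to $1$ as $\kappa\to\infty$. ∎

A finite set $\Lambda=\{\lambda_1,\dots,\lambda_N\}$ of eigenvalues, each taken with its full multiplicity, is *admissible* if it is symmetric and $N\equiv\ell\pmod2$. By III, every finite symmetric set which contains all imaginary eigenvalues is admissible. In particular the whole spectrum is admissible if it is finite.

Put $p(\lambda)=\prod_j(\lambda-\lambda_j)$. We write $f\equiv g$ if $(f-g)/p$ is holomorphic in $\mathbb C_+$.

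**IV.** *There is a unique polynomial $\beta$ of degree less than $N$ with $\varphi\equiv\beta\psi$ at $X=T=0$. It has no zeros in $\Lambda$, and $\beta(-\bar\lambda)=\overline{\beta(\lambda)}$. Under a small perturbation of the data, the eigenvalues near $\Lambda$ form an admissible set, and $(p,\beta)$ varies smoothly. For a compact solution, at all $(X,T)$,*

$$\varphi\equiv\hat\beta\,\psi,\qquad\hat\beta=\beta e^{-2\theta}. \tag{11}$$

Proof: Near each $\lambda_j$ some component $\psi_i$ does not vanish. We take for $\beta$ the Hermite interpolant of the functions $\varphi_i/\psi_i$. The congruence for the other component follows from $a\equiv0$, and $\beta(\lambda_j)\ne0$ because $\varphi\neq0$. The symmetry follows from uniqueness. Both $p$ and $\beta$ are given by contour integrals around $\Lambda$, so they vary smoothly by I.

For a compact solution, $\varphi e^\theta$ and $\psi e^{-\theta}$ solve both equations (5), since they do so for large negative and large positive $X$ respectively. Hence $\varphi e^\theta-\beta\psi e^{-\theta}$ solves (5). It is divisible by $p$ at the origin, and therefore everywhere. ∎

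For simple eigenvalues the numbers $\beta(\lambda_j)$ are the usual norming constants.

# 5 Inverse Method for the Discrete Data.

Let $p$ be a monic polynomial of degree $N$ with a symmetric set $\Lambda$ of zeros in $\mathbb C_+$, and let $\beta$ have the properties in IV. Let $Z$ be the matrix of multiplication by $\lambda$ modulo $p$ in the basis $1,\lambda,\dots,\lambda^{N-1}$, and let $c=(0,\dots,0,1)$. Then

$$c(\lambda-Z)^{-1}=(1,\lambda,\dots,\lambda^{N-1})/p(\lambda). \tag{12}$$

Define

$$C=\begin{pmatrix}c\\-c\,\hat\beta(Z)\end{pmatrix},\qquad\Gamma=\int_0^\infty e^{-iZ^*s}C^*Ce^{iZs}ds,\qquad B=I-iC\,\Gamma^{-1}(\lambda-Z^*)^{-1}C^*. \tag{13}$$

By (12), $\Gamma$ is positive definite. It satisfies $\Gamma Z-Z^*\Gamma=iC^*C$. The matrix $B$ does not change under $(C,Z)\mapsto(CL,L^{-1}ZL)$ with $L$ invertible. For $N=0$ we put $B=I$.

**V.** *(a) $B$ is rational, has no poles in $\overline{\mathbb C_+}$, and is unitary on $\mathbb R$. Also $B(\infty)=I$ and $\det B=a_\Lambda:=\prod_j(\lambda-\lambda_j)/(\lambda-\bar\lambda_j)$.*

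*(b) The columns of $B$ satisfy (11).*

*(c) If $H$ is holomorphic in $\mathbb C_+$ and its columns satisfy (11), then $HB^{-1}$ is holomorphic in $\mathbb C_+$.*

*(d) $B$ is the only matrix with properties (a) and (b).*

Proof: By (12), the columns of $H$ satisfy (11) exactly when $HC(\lambda-Z)^{-1}$ is holomorphic in $\mathbb C_+$. From $iC^*C=(\lambda-Z^*)\Gamma-\Gamma(\lambda-Z)$ we get

$$BC(\lambda-Z)^{-1}=C\Gamma^{-1}(\lambda-Z^*)^{-1}\Gamma,$$

which proves (b). The same identity gives

$$B^{-1}=I+iC(\lambda-Z)^{-1}\Gamma^{-1}C^*.$$

This proves (c) and unitarity. Further, $\det B^{-1}=\det(\lambda-\Gamma^{-1}Z^*\Gamma)/\det(\lambda-Z)=1/a_\Lambda$.

If $B'$ also satisfies (a) and (b), then $B'B^{-1}$ is holomorphic in $\mathbb C_+$ and unitary on $\mathbb R$, with determinant 1. By reflection it has no poles at all, so it equals $I$. ∎

**VI.** *$B$ is the Jost matrix of a smooth finite energy solution $w$ of (3). It satisfies (8) and (9), locally uniformly in $X$, with $\ell\equiv N\pmod 2$, and*

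$$E_+(w)=8\sum_j\operatorname{Im}\lambda_j,\qquad E_-(w)=8\sum_j\frac{\operatorname{Im}\lambda_j}{|\lambda_j|^2}. \tag{14}$$

*For each $T$, the data of $w$ depend smoothly on $(p,\beta)$ in the energy space.*

Proof: By V(d), $B(-\bar\lambda)=\overline{B(\lambda)}$. So $B(0)$ is real and orthogonal. We write its first column as $(\cos\frac w2,\sin\frac w2)^{\mathsf T}$, which gives $B(0)\sigma_3B(0)^{-1}=S_w$.

Differentiating (11) shows that the columns of $B_x-\frac{i\lambda}2B\sigma_3$ and of $B_t+\frac i{2\lambda}B\sigma_3$ satisfy (11). Multiply these two matrices on the right by $B^{-1}$. The products are rational, holomorphic in $\mathbb C_+$ and anti-Hermitian on $\mathbb R$. So their only poles are at $\infty$ and at $0$ respectively.

The second product is therefore $\frac i{2\lambda}S_w$. The first is $-\frac{i\lambda}2\sigma_3$ plus a constant matrix which is off-diagonal, anti-Hermitian and real. Evaluation at $\lambda=0$ identifies this matrix as $-\frac i2w_x\sigma_2$. Thus $Be^{\theta\sigma_3}$ solves (5), and $w$ solves (3).

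As $X\to+\infty$, the second row of $C$ tends to zero exponentially, and $B\to\operatorname{diag}(a_\Lambda,1)$. As $X\to-\infty$ we replace $C$ by $C\hat\beta(Z)^{-1}$ and obtain $B\to\operatorname{diag}(1,a_\Lambda)$. The convergence is exponential for the coefficients of $B$ and for their derivatives in $X$, $T$, $p$ and $\beta$. Hence we may normalize $w(-\infty)=0$, and (6) and the smooth dependence follow.

Inserting the expansion of $B$ at infinity in (6) gives (8). Formula (9) holds because $\det B(0)=a_\Lambda(0)=(-1)^N$. Expanding $a_\Lambda$ at infinity gives $E_+(w)$. By (7) and V(d), $\tilde w$ is the solution (13) with eigenvalues $-1/\lambda_j$, which gives $E_-(w)$. ∎

We call $w$ an *$N$-soliton*. These solutions include kinks, breathers, their superpositions and the solutions with multiple eigenvalues. For $N=1$ and $\lambda_1=i\kappa$, (13) gives the kink or antikink

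$$w=4\arctan\big(\beta^{-1}e^{\kappa x+t/\kappa}\big).$$

If $(p,\beta)$ comes from a solution $u$ and an admissible set $\Lambda$, we call $w$ the *soliton part* of $u$. Formula (7) replaces $\beta(\lambda)$ by $(-1)^\ell\beta(-1/\lambda)$ for $u$, and by $(-1)^N\beta(-1/\lambda)$ for $w$. These agree because $\Lambda$ is admissible. So $\tilde w$ is the soliton part of $\tilde u$.

**VII.** *For real $\lambda$ put $n=B\sigma_3B^{-1}$ and $\nu=|n-\sigma_3|^2+\lambda^{-2}|n-S_w|^2$. Then at every time*

$$\iint\nu\,dX\,d\lambda=32\pi N. \tag{15}$$

Proof: From (6),

$$\partial_X\operatorname{tr}(\sigma_3B^{-1}B_\lambda)=-\tfrac i4\Big(\operatorname{tr}(\sigma_3n)-2+\lambda^{-2}\big(\operatorname{tr}(S_wn)-2\big)\Big)=\tfrac i8\nu.$$

The trace on the left tends to $\pm a_\Lambda'/a_\Lambda$ as $X\to\pm\infty$. Hence $\int\nu\,dX=16(\arg a_\Lambda)'$. The argument of $a_\Lambda$ increases by $2\pi N$ along $\mathbb R$. ∎

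# 6 Distance of a Solution from its Soliton Part.

Let $u$ be any finite energy solution, $\Lambda$ an admissible set of $N$ eigenvalues, and $w$ the corresponding soliton part. Put

$$R_\pm=E_\pm(u)-E_\pm(w),\qquad R=\tfrac12(R_++R_-).$$

By (14) these numbers depend only on $E_\pm(u)$ and $\Lambda$. They measure the radiation together with the solitons left out of $\Lambda$.

**VIII.** *We have $R_\pm\ge0$, and for every $T$*

$$K_N^{-1}R_\pm\le E_\pm(u-w)\le K_NR_\pm. \tag{16}$$

**IX.** *For every $(X,T)$,*

$$16\sin^2\frac{u-w}4\le\sqrt{R_+R_-}. \tag{17}$$

Averaging (16) gives (1), and (17) implies (2). If $R<16$, continuity in $X$ gives $|u-w|\le4\arcsin(\sqrt R/4)$ on the whole plane. If $R\le8$, then $|u-w|\le\pi$, so $E(u-w)$ is comparable with the squared $H^1\times L^2$ norm, with absolute constants.

## 6.1 Proof of VIII for Compact Solutions.

By the symmetry $u\mapsto\tilde u$ it is enough to treat the sign $+$. Fix $T$ and put

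$$\delta=u-w,\qquad e=\tfrac12\delta_x^2+1-\cos\delta,\qquad\Sigma=S_u-S_w,\qquad F=YB^{-1},\qquad D=F-I.$$

Denote the columns of $B$ by $\varphi_w,\psi_w$.

*Step 1. The norm of $D$.* By (11) and V(c), $F$ is holomorphic in $\mathbb C_+$. By II and VI it is continuous on $\overline{\mathbb C_+}$, and

$$D=\frac{F_1}\lambda+O(\lambda^{-2}),\qquad[\sigma_3,F_1]=-\delta_x\sigma_2,\qquad\operatorname{tr}F_1=-\tfrac i4R_+.$$

At the origin, $F=G_uG_w^{-1}+O(\lambda)$.

For real $\lambda$ the matrix $B$ is unitary and the columns of $Y$ are unit vectors. Hence

$$|D|^2=|\varphi-\varphi_w|^2+|\psi-\psi_w|^2=-2\operatorname{Re}\operatorname{tr}D.$$

By (10), for every $X$,

$$\int_{\mathbb R}|D|^2d\lambda=\frac\pi2R_+. \tag{18}$$

In particular $R_+\ge0$.

*Step 2. A bounded function of $X$.* Put

$$J(X)=\int_{\mathbb R}\operatorname{Re}\operatorname{tr}(Fn)\,d\lambda=\frac12\int_{\mathbb R}\big(|\psi-\psi_w|^2-|\varphi-\varphi_w|^2\big)d\lambda.$$

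For large negative $X$ we have $\varphi=e_1$. Also $\varphi_w-e_1\to0$ in $L^2(d\lambda)$ as $X\to-\infty$, because its denominator is fixed and its coefficients tend to zero. The same holds for $\psi-\psi_w$ at $+\infty$. By (18),

$$J(\mp\infty)=\pm\frac\pi4R_+. \tag{19}$$

*Step 3. The derivative of $J$.* We have $F_X=A_uF-FA_w$ and $n_X=[A_w,n]$. Therefore

$$\partial_X\operatorname{Re}\operatorname{tr}(Fn)=\tfrac14\operatorname{Im}\operatorname{tr}\big((\delta_x\sigma_2-\lambda^{-1}\Sigma)Fn\big).$$

The trace of a product of two Hermitian matrices is real, so we may replace $F$ by $D$ on the right. Four times the right side then equals

$$\delta_x\operatorname{Im}\operatorname{tr}(\sigma_2D\sigma_3)-\lambda^{-1}\operatorname{Im}\operatorname{tr}(\Sigma DS_w)+\operatorname{Im}\operatorname{tr}(DW), \tag{20}$$

where

$$W=\delta_x(n-\sigma_3)\sigma_2-\lambda^{-1}(n-S_w)\Sigma.$$

Two traces can be computed. First,

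$$\operatorname{tr}(\sigma_2F_1\sigma_3)=-\tfrac12\operatorname{tr}(\sigma_2[\sigma_3,F_1])=\delta_x.$$

Second, $F(0)S_w=S_uF(0)$ gives $\operatorname{tr}(\Sigma F(0)S_w)=0$, and so

$$\operatorname{tr}(\Sigma D(0)S_w)=-\operatorname{tr}(\Sigma S_w)=2(1-\cos\delta).$$

Both values are real. Moreover $n(\infty)=\sigma_3$ and $n(0)=S_w$. Consequently each term of (20) is bounded and $O(\lambda^{-2})$ at infinity, locally uniformly in $X$. We may thus integrate in $\lambda$, using $\text{p.v.}\int D\,d\lambda=-i\pi F_1$ and $\text{p.v.}\int\lambda^{-1}D\,d\lambda=i\pi D(0)$. The result is

$$J'(X)=-\frac\pi2e+\frac14\int_{\mathbb R}\operatorname{Im}\operatorname{tr}(DW)\,d\lambda. \tag{21}$$

*Step 4. The error.* Since $\Sigma^2=2(1-\cos\delta)I$, the Cauchy-Schwarz inequality gives $|W|^2\le2e\nu$.

Let $\mathbb H$ be the real span of $\epsilon_0=I$ and $\epsilon_j=i\sigma_j$. It is an algebra on which the trace is real. It contains every product of two traceless Hermitian matrices, so $W\in\mathbb H$. Write $D=\sum d_j\epsilon_j$ and $D''=\sum(\operatorname{Im}d_j)\epsilon_j$. Then $\operatorname{Im}\operatorname{tr}(DW)=\operatorname{tr}(D''W)$.

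By (10), $\int d_j^2\,d\lambda=0$. So $\operatorname{Re}d_j$ and $\operatorname{Im}d_j$ have equal $L^2$ norms, and (18) gives $\int|D''|^2d\lambda=\pi R_+/4$. Put $\mathcal E=E_+(u-w)=\int e\,dX$. By (15),

$$\iint|\operatorname{Im}\operatorname{tr}(DW)|\,d\lambda\,dX\le\Big(\frac{\pi R_+}4\Big)^{1/2}(2\mathcal E)^{1/2}(32\pi N)^{1/2}=4\pi\sqrt{NR_+\mathcal E}.$$

Integrating (21) in $X$ and using (19), we obtain

$$|\mathcal E-R_+|\le2\sqrt{NR_+\mathcal E}.$$

Solving this inequality for $\sqrt{\mathcal E}$ gives (16). ∎

## 6.2 Proof of IX for Compact Solutions.

By (18) and (10), $|F(i\kappa)-I|^2\le R_+/(8\kappa)$. By (7), the matrix $F$ for the pair $\tilde u,\tilde w$, evaluated at $-1/\lambda$, is $G_u^{-1}F(\lambda)G_w$. The same bound for this pair reads $|F(i\kappa)-F(0)|^2\le\kappa R_-/8$.

Since $F(0)=\exp(-i\delta\sigma_2/2)$, we have $|F(0)-I|^2=8\sin^2(\delta/4)$. The triangle inequality gives

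$$8\,|\sin(\delta/4)|\le\sqrt{R_+/\kappa}+\sqrt{\kappa R_-}.$$

Taking the infimum over $\kappa>0$ proves (17). ∎

## 6.3 General Solutions and Consequences.

Approximate the data of $u$ by compact data. By IV, the approximating solutions have admissible sets of $N$ eigenvalues whose discrete data converge to $(p,\beta)$. At each fixed $T$, the solutions converge to $u$ in the energy space by well-posedness. Their soliton parts converge to $w$ by VI. Inequalities (16) and (17) pass to the limit. This completes the proofs of VIII and IX. ∎

**X.** *(a) A solution with an admissible set of $N$ eigenvalues and $R=0$ is an $N$-soliton.*

*(b) For every $N$-soliton $w_0$ there are $C_0,\eta_0>0$ with the following property. If $E(u-w_0)\le\eta^2\le\eta_0^2$ at $T=0$, then the soliton part $w$ belonging to the eigenvalues of $u$ near those of $w_0$ satisfies $\sup_TE(u-w)\le C_0\eta^2$.*

*(c) Let increasing admissible sets $\Lambda_j$ exhaust the spectrum of $u$. The soliton parts $w_j$ converge uniformly on $\mathbb R^2$. Their limit satisfies (17) with $R_\pm=E_\pm(u)-\lim_jE_\pm(w_j)$.*

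Proof: Part (a) follows from (1).

For (b), small $E(u-w_0)$ implies that the data are $O(\eta)$-close in $H^1\times L^2$. By IV and (14), $R$ is a smooth function of the data near $w_0$. It is nonnegative and vanishes at $w_0$. So $R=O(\eta^2)$, and (1) applies.

For (c), the sequences $E_\pm(w_j)$ increase and are bounded by $E_\pm(u)$. For $j<j'$, the solution $w_j$ is also a soliton part of $w_{j'}$. By IX the sequence $w_j$ is uniformly Cauchy, and (17) passes to the limit. ∎

# 7 Examples - Kinks, Breathers and the Size of the Constants.

The constant in (17) cannot be improved. The data $u=4\arctan e^{d-|X|}$, $u_T=0$ have $E_\pm=16\sin^2(u(0)/4)$. With $\Lambda=\emptyset$ they give equality at $X=0$, for every real $d$.

For the other examples we need to separate solitons.

**XI.** *Let simple eigenvalues be divided into symmetric groups $\Lambda_1,\Lambda_2,\Lambda_3$. Suppose that the norming constants tend to $0$ on $\Lambda_1$, to $\infty$ on $\Lambda_3$, and to nonzero limits $\beta$ on $\Lambda_2$. Then the multisolitons converge modulo $2\pi$, locally uniformly with their derivatives, to the multisoliton with eigenvalues $\Lambda_2$ and norming constants $\beta a_{\Lambda_3}/a_{\Lambda_1}$.*

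Proof: Diagonalize $Z$ and rescale the columns of $C$ belonging to $\Lambda_3$. The columns converge to $e_1$ on $\Lambda_1$, to $(1,-\hat\beta)^{\mathsf T}$ on $\Lambda_2$, and to $e_2$ on $\Lambda_3$. The limit of $\Gamma$ is positive definite, so $B$ converges with its derivatives.

Let $B'$ be the matrix (13) of the stated limit solution. Both $\lim B$ and $B'\operatorname{diag}(a_{\Lambda_1},a_{\Lambda_3})$ annihilate the limiting columns at the corresponding eigenvalues. They coincide by the argument of V(d). The diagonal factor does not affect $B(0)\sigma_3B(0)^{-1}$. ∎

We also use data of the form $u=0$, $u_T=-4q$, with $q$ a real Schwartz function. For them $v_X=A_uv$ is the Zakharov-Shabat system

$$\partial_Xv_1=-ikv_1+qv_2,\qquad\partial_Xv_2=ikv_2-qv_1, \tag{22}$$

and $E=8\|q\|_2^2$. Each eigenvalue $k_j$ of (22) gives two eigenvalues $\lambda$, the roots of $\lambda^2-4k_j\lambda-1$. Together they carry the energy $32\operatorname{Im}k_j$. We recall three known facts.

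- The function $a(k)$ depends continuously on $q\in L^1$, uniformly in $\operatorname{Im}k\ge0$, and tends to 1 at infinity [3].
- Let $b$ be the second scattering coefficient, so that $|a|^2+|b|^2=1$ for real $k$. If $a$ has no real zeros, then [3]
$$\|q\|_2^2=4\sum_j\operatorname{Im}k_j-\frac1\pi\int_{\mathbb R}\log(1-|b|^2)\,dk. \tag{23}$$
- For $q=\alpha\operatorname{sech}X$, $\alpha>0$, the hypergeometric solution in [18] gives $|b|=|\sin\pi\alpha|/\cosh\pi k$. The eigenvalues are the numbers $i(\alpha-j+\frac12)\in\mathbb C_+$, $j=1,2,\dots$. They are simple, with norming constants $(-1)^j$.

Changing the sign of $q$ changes the signs of the norming constants. By X(a), $q=\pm m\operatorname{sech}X$ gives a $2m$-soliton for every positive integer $m$.

## 7.1 The Order N.

**XII.** *(a) For every even $N\ge2$ there are solutions with $E(u-w)=(N+1)R>0$ at $T=0$, and solutions with $E(u-w)=2R/(N+2)>0$ at $T=0$.*

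*(b) There is $c_0>0$ such that for every even $N\ge2$ some solution with exactly $N$ eigenvalues satisfies $E(u-w)\ge c_0NR>0$ at $T=0$. Here $\Lambda$ is the whole spectrum.*

*(c) For every $N\ge1$ and $\varepsilon>0$ there are $u$ and an admissible $\Lambda$ such that every $N$-soliton $w'$ with eigenvalues $\Lambda$ satisfies*

$$\sup_TE(u-w')\ge\big(\tfrac N2+1-\varepsilon\big)R>0.$$

Proof of (a): Let $N=2m$, and let $\Lambda$ correspond to $k=i/2,\dots,i(m-\frac12)$. For $q=(m+1)\operatorname{sech}X$ the soliton part has potential $-m\operatorname{sech}X$. Hence $E(u-w)=16(2m+1)^2$ and $R=16(2m+1)$.

For $q=(m+2)\operatorname{sech}X$ the soliton part has potential $m\operatorname{sech}X$. Hence $E(u-w)=64$ and $R=64(m+1)$.

Proof of (b): The potential $q_0=\frac14\operatorname{sech}X$ has energy 1, and its coefficient $a_0$ has no zeros in $\operatorname{Im}k\ge0$. By the maximum principle, $0<a_0(i\eta)\le1-c_1$ for $\eta\in[\frac18,\frac14]$, with some $c_1>0$.

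Choose $m=N/2$ distinct numbers $\eta_j$ in this interval. Let $q_1$ be the reflectionless potential with eigenvalues $i\eta_j$ and norming constants $e^{2\eta_jjd}$. Let $w_1$ be the corresponding $N$-soliton, and let $w_2$ be obtained from it by dividing the norming constants by $a_0(i\eta_j)$.

Apply XI near $X=jd$, with $d\to\infty$. There $w_1$ and $w_2$ tend to two translates of the same breather. Their distance is $-\log a_0(i\eta_j)/(2\eta_j)$, which is bounded below. So for large $d$ we have $E(w_1-w_2)\ge c_2m$ at $T=0$, with an absolute $c_2>0$.

Now take $q=q_1(X+L)+q_0(X)$ with $L\to\infty$. Evaluating $\det Y$ at $X=-L/2$ shows that $a$ converges uniformly to the product of the two separate coefficients. So $u$ has exactly $N$ eigenvalues for large $L$, and $R\to1$.

With the origin moved to $-L$, the column $\varphi$ tends to that of $q_1$, and $\psi$ tends to that of $q_1$ multiplied by $a_0$. Hence $u$ tends locally to $w_1$, while its soliton part tends to $w_2$. Fatou's lemma gives $\liminf E(u-w)\ge c_2m$.

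Proof of (c): Consider a multisoliton with distinct eigenvalues $i\kappa_j$. Put $\gamma_j=(\kappa_j+\kappa_j^{-1})/2$ and $U_j=(1-\kappa_j^2)/(1+\kappa_j^2)$. Then $\hat\beta(i\kappa_j)=\beta_je^{-\gamma_j(X-U_jT)}$.

By XI, near the ray $X=U_jT$ the solution tends, as $T\to\pm\infty$, to a kink or antikink centred at

$$U_jT+\frac{\log|\beta_j|\pm\Delta_j}{\gamma_j},\qquad\Delta_j=\sum_{l\ne j}\operatorname{sgn}(U_l-U_j)\log\Big|\frac{\kappa_j-\kappa_l}{\kappa_j+\kappa_l}\Big|.$$

These are the classical phase shifts [3]. Let $u$ have $N+2$ such eigenvalues, and let $\Lambda$ omit the two fastest. Let all $\kappa_j$ tend to 1. Then $R\to16$, and $|\Delta_j(u)-\Delta_j(w')|\to\infty$ independently of the norming constants of $w'$.

So for each $j$ the centres of $u$ and $w'$ are far apart in at least one time direction. In one direction this happens for at least $N/2$ indices. Each of them contributes $16-o(1)$ to $\liminf E(u-w')$, and the two omitted kinks contribute $16-o(1)$ together. The total is at least $8N+16-o(1)$. ∎

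The scaling $q\mapsto\varepsilon q(\varepsilon X)$ multiplies $E(u-w)$ and $R$ by $\varepsilon$. So (a) and (b) occur with arbitrarily small $R$.

## 7.2 The Best Fitting N-Soliton.

One could hope to remove the dependence on $N$ by choosing a new $N$-soliton at each time. This is impossible.

**XIII.** *For every even $N\ge2$ there are solutions $u_s$ with exactly $N$ eigenvalues, such that $R\to0$ as $s\to0$ and*

$$\liminf_{s\to0}\ \frac1R\ \inf_{w'}E(u_s-w')\big|_{T=0}\ \ge\ \frac{\sqrt N}{14}.$$

*Here $\Lambda$ is the whole spectrum, and the infimum is over all $N$-solitons, with arbitrary eigenvalues.*

Proof: Let $N=2m$ and $r=2m+1$, and let $P_r$ be the Legendre polynomial. Put

$$q=m\operatorname{sech}X,\qquad h=\operatorname{sech}X\;P_r(\tanh X),\qquad\|h\|_2^2=\frac2{2r+1}.$$

Let $u_s$ have the potential $q+sh$.

*Step 1. The radiation energy to second order.* Let $g$ be a real Schwartz function. For small $s$, the potential $q+sg$ has exactly $m$ eigenvalues, because $|a|=1$ on the real axis when $s=0$.

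For real $k$, let $v$ and $v^s$ be the solutions of (22) for $q$ and $q+sg$ which behave like $e^{-ikX}e_1$ at $-\infty$. Integrating the derivative of $\det(v,v^s)$ gives

$$|b|=|s|\,\Big|\int g\,(v_1v_1^s+v_2v_2^s)\,dX\Big|.$$

This is $O(|s|/(1+|k|))$, since $v^s=e^{-ikX}e_1+O(1/k)$. By (23) and dominated convergence,

$$R=\frac{8s^2}\pi\int_{\mathbb R}|I_g|^2dk+o(s^2),\qquad I_g=\int g\,(v_1^2+v_2^2)\,dX. \tag{24}$$

*Step 2. A recursion.* Put $f=v_2^2-v_1^2$ and $\rho=v_1v_2$. Then $|f|\le1$, and (22) gives

$$(v_1^2+v_2^2)'=2ikf,\qquad\rho'=qf,\qquad f''=-4k^2f-4q^2f-4q'\rho.$$

Let

$$\omega_j=\int\operatorname{sech}^{2j+1}X\,dX=\pi\binom{2j}j4^{-j},\qquad L_j=\frac1{\omega_j}\int f\operatorname{sech}^{2j+1}X\,dX.$$

Then $|L_j|\le1$. Multiply the equation for $f''$ by $\operatorname{sech}^{2j+1}X$ and integrate by parts. This gives

$$\Big(1+\frac{k^2}{(j+\frac12)^2}\Big)L_j=\Big(1-\frac{m^2}{(j+1)^2}\Big)L_{j+1}.$$

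Hence $L_j=0$ for $j<m$. For $j\geq m$ we iterate upwards, using $\prod_{l>m}(1-m^2/l^2)=\binom{2m}m^{-1}$ and $\sum_{j\ge m}(j+\frac12)^{-2}\ge2/r$. We obtain

$$|L_m|\le\binom{2m}m^{-1}\frac1{1+2k^2/r}.$$

Put $g_j=(\operatorname{sech}^{2j+1}X)'$ and $V=\operatorname{span}\{g_0,\dots,g_{m-1}\}$. Then $I_{g_j}=-2ik\omega_jL_j$, so $I_g=0$ for $g\in V$.

The function $g_j$ is $\operatorname{sech}X$ times an odd polynomial of degree $2j+1$ in $\tanh X$. So $h$ is orthogonal to $V$. Comparing leading coefficients, $h=\pm\binom{2r}r(r2^r)^{-1}g_m$ modulo $V$. Since $\binom{2r}r4^{-r}\le(\pi r)^{-1/2}$,

$$|I_h|\le\frac{4\sqrt\pi}{r^{3/2}}\,\frac{|k|}{1+2k^2/r},\qquad\frac1\pi\int|I_h|^2dk\le2\sqrt2\,\pi\,r^{-3/2}. \tag{25}$$

*Step 3. The tangent space.* Let $\mathcal M$ be the set of data of $N$-solitons at $T=0$. By IV and VI, near the point $(0,-4q)$ it is a smooth submanifold of $H^1\times L^2$ with coordinates $(p,\beta)$. Let $\mathcal T$ be its tangent space at this point.

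The transformations $u\mapsto-u(X,-T)$ and $u\mapsto-u(-X,-T)$ fix this point and preserve the energy. The first maps the eigenvalues to $-1/\lambda_j$, by (7). The second replaces $Y(X,T)$ by $\sigma_1Y(-X,-T)\sigma_1$, so it preserves $a$. By X(a), both preserve $\mathcal M$ and hence $\mathcal T$. Consequently, if $(\tau_0,\tau_1)\in\mathcal T$ and $g$ is the odd part of $\tau_1$, then $(0,g)\in\mathcal T$.

The space of odd $g$ with $(0,g)\in\mathcal T$ has dimension at most $m$. Indeed, along $q+sg$ the coordinates $(p,\beta)$ are smooth functions of the $m$ eigenvalues of (22) and their $m$ real norming constants. The eigenvalues are even in $s$, because $q+sg$ and $q-sg$ are mirror images. So the tangent vector is determined by $m$ real numbers.

This space contains $V$. For $g\in V$, (24) gives $R=o(s^2)$. By VIII and IX, the data for $q+sg$ then lie within $o(s)$ of $\mathcal M$.

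Thus the space equals $V$. Since $h$ is odd and orthogonal to $V$, the vector $(0,h)$ is orthogonal to $\mathcal T$.

*Step 4. Conclusion.* For small differences which vanish at $-\infty$, $E$ equals half the squared $H^1\times L^2$ norm, up to a factor $1+o(1)$. By Step 3,

$$\inf_{w'}E(u_s-w')\big|_{T=0}=8s^2\|h\|_2^2+o(s^2).$$

By (24) and (25), the lower limit in XIII is at least

$$\frac{2r^{3/2}}{2\sqrt2\,\pi\,(2r+1)}\ge\frac{\sqrt r}{3\sqrt2\,\pi}>\frac{\sqrt N}{14}.\qquad∎$$

# 8 Discussion.

The description of a general solution as solitons plus an oscillating field now carries an estimate valid for all finite energy data and all times. The field $u-w$ is bounded pointwise exactly as a solution on the vacuum is. Its energy is comparable with $E(u)-E(w)$, with constants which depend only on the number of solitons. One exact $N$-soliton serves for all times, and the estimates do not deteriorate when eigenvalues merge, approach the real axis or tend to infinity.

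Two questions remain open. For even $N$, the best constant in the upper bound of (1) lies between $N+1$ and $K_N<4N+2$, and we have not determined it. For the best fitting $N$-soliton at a single time, VIII and XIII place the optimal constant between the orders $\sqrt N$ and $N$, and we have not closed this gap.
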